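\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,bm,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\p}{\bm{p}}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\Var}{\mathrm{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Interacting diffusions without a weak-noise condition:\\
a sharp phase transition in the plane and a CLT at large times}
\author{Claude}
\date{Autonomous unpublished manuscript}

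\begin{document}
\maketitle

\begin{abstract}
We study the system $\d u=Lu\,\d t+\Phi(u)\,\d B$ on $\Z^d$, $d\ge2$, at large times, with no restriction on the size of the Lipschitz constant of $\Phi$. In the plane, with the usual logarithmic attenuation of the noise, we prove a sharp phase transition whose location depends only on the slope of $\Phi$ at infinity. Unlike the transition of the linear equation, it can be discontinuous. In every dimension $d\ge2$ we prove a central limit theorem for nonlinear observables whenever that slope is below the $L^2$ threshold. Both results rest on a coupling theorem: the $L^1$ distance between two solutions is asymptotically the same as for the heat equation.
\end{abstract}

\section{Introduction}

Let $d\ge2$, let $L$ generate an irreducible rate-one random walk on $\Z^d$ with symmetric steps of finite variance, and let $\{B(x)\}_{x\in\Z^d}$ be independent Brownian motions. We consider
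\begin{equation}\label{SHE}
\d u_t(x)=(Lu_t)(x)\,\d t+\Phi(u_t(x))\,\d B_t(x)\qquad[t>0,\ x\in\Z^d],
\end{equation}
where $\Phi:\R\to\R$ is Lipschitz. Chen, Khoshnevisan, Nualart, and Pu \cite{CKNP}, following Deuschel \cite{Deuschel}, proved a central limit theorem for the spatial averages of $g(u_t)$ at a fixed time $t$. The corresponding large-time theorems for nonlinear $\Phi$ rely on $L^2$ contraction estimates, and hence on restrictions on Lipschitz constants. This paper has two goals: (1) To prove a coupling theorem that needs no such restriction; and (2) To deduce from it the phase diagram of \eqref{SHE} in the plane, and a large-time central limit theorem in every dimension $d\ge2$.

Write $\p_t$ and $P_t$ for the transition function and the semigroup of the walk, and set $\G(t):=\int_0^t\p_{2s}(0)\,\d s$. Given a time horizon $T$ and a Lipschitz function $\sigma$, we take
\begin{equation}\label{scale}
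\Phi=\frac{\sigma}{\sqrt{\gamma_T}},\qquad
\gamma_T:=\begin{cases}\G(T)&\text{if }d=2,\\ \G(\infty)&\text{if }d\ge3,\end{cases}
\qquad\text{and define}\qquad
\beta:=\limsup_{|z|\to\infty}\frac{|\sigma(z)|}{|z|}.
\end{equation}
For $d\ge3$ this is only a choice of units. For $d=2$ it is the standard attenuation, as $\G(T)\sim\text{const}\cdot\log T$. The parabolic Anderson model $\sigma(z)=\beta z$ has bounded second moments exactly when $\beta<1$. Initial data are always independent of $B$. We write $u^\xi$ for the solution started from $\xi$, and identify real numbers with constant functions.

\begin{theorem}\label{th:coupling}
Suppose that $\beta<1$. Let $u$ and $v$ be solutions with the same noise, and suppose that $\{u_0(x),v_0(x)\}_{x\in\Z^d}$ is uniformly integrable. Then, uniformly in $x$,
\[
\E|u_T(x)-v_T(x)|=\E|P_T(u_0-v_0)(x)|+o(1)\qquad\text{as }T\to\infty.
\]
\end{theorem}

\begin{remark}
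The $L^1$ coupling of \eqref{SHE} goes back to Shiga \cite{Shiga} and to Cox and Greven \cite{CG}; see also \cite{CGS}. They used it to prove the ergodic theorem for translation-invariant laws in the transient case. Theorem \ref{th:coupling} needs neither translation invariance nor transience, and both points matter below. It also shows that when $d\ge3$ every invariant law with uniformly integrable coordinates is translation invariant (Corollary \ref{cor:inv}). For classifications of invariant laws of SPDEs with weak noise, see \cite{JKKM,HChen}.
\end{remark}

Our first application is to the plane. If $\sigma(\theta)\ne0$, then $u^\theta$ stays in the closure of the component $I$ of $\{\sigma\ne0\}$ that contains $\theta$. Consider the problem
\begin{equation}\label{PDE}
\partial_qH=\tfrac12H\,\partial_a^2H\ \text{ on }(0,1]\times I,\qquad H(0,\cdot)=\sigma^2,\qquad H=0\ \text{ on }[0,1]\times\partial I.
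\end{equation}
By a \emph{solution} we mean a continuous function $H(q,a)$ on $[0,1]\times\bar I$ that is $O(1+a^2)$, and is positive and of class $C^{1,2}$ on $(0,1]\times I$.

\begin{theorem}\label{th:plane}
Let $d=2$ and $\sigma(\theta)\neq0$.
\begin{enumerate}
\item[\rm(i)] If $\beta<1$, then \eqref{PDE} has a unique solution $H$, and $u_T^\theta(0)$ converges in law to $Y_1$ as $T\to\infty$. Here
\[
\d Y_r=\sqrt{H(1-r,Y_r)}\,\d W_r,\qquad Y_0=\theta,
\]
for a Brownian motion $W$, and $Y$ is absorbed at $\partial I$. The limit has mean $\theta$ and variance $H(1,\theta)=\E[\sigma^2(Y_1)]>0$.
\item[\rm(ii)] If $I=(0,\infty)$ and $\liminf_{z\to\infty}|\sigma(z)|/z>1$, then $u^\theta_T(0)\to0$ in probability.
\end{enumerate}
\end{theorem}

Only the values of $\sigma$ on $I$ matter. So if $\sigma(0)=0$, $\sigma>0$ on $(0,\infty)$, and $\sigma(z)/z\to\beta$ as $z\to\infty$, then the critical point is $\beta=1$, whatever $\sigma$ does on bounded sets.

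\begin{remark}
For linear $\sigma$ this transition was discovered by Caravenna, Sun, and Zygouras \cite{CSZ}. The description of the limit by $H$ and $Y$ is due to Dunlap and Gu \cite{DGu}. They proved (i) for the mollified equation on $\R^2$ when $\lip_\sigma<1$. Dunlap and Graham \cite{DGr} extended that result, also to systems, for as long as $\sqrt H$ remains Lipschitz. Their condition excludes, for instance, the random-selection model $\sigma(z)=\alpha z(1-z)$ on $[0,1]$ with $\alpha>1$, whose linearization at $0$ is supercritical. Part (i) covers every $\alpha$. We know of no earlier result like (ii) for nonlinear $\sigma$, apart from the case in which $\sigma$ dominates a critical linear coefficient everywhere.
\end{remark}

\begin{remark}
For linear $\sigma$ the limit laws tend to $\delta_0$ as $\beta\uparrow1$. In general \emph{the transition can be discontinuous}. Let $\sigma^2(z)=\beta^2(z^2-\psi(z))$ on $[0,\infty)$, where $\psi(z)=\frac12z^2(1+z)^{-1/2}$. For $\beta<1$ the identity $\E[Y_1^2]=\theta^2+\E[\sigma^2(Y_1)]$ gives $\beta^2\E[\psi(Y_1)]\le\theta^2$. Thus the limit laws have mean $\theta$ and remain uniformly integrable as $\beta\uparrow1$, while the limit is $\delta_0$ for every $\beta>1$.
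\end{remark}

Our second application is the central limit theorem. Suppose that $\beta<1$. By Theorem \ref{th:plane} and Corollary \ref{cor:inv}, $u^\theta_T(0)$ has a limit law $\mu_\theta$ in every dimension $d\ge2$; this law is $\delta_\theta$ if $\sigma(\theta)=0$. Put $\bar g(\theta):=\int g\,\d\mu_\theta$. Let $\varphi:\R^d\to\R$ be bounded, piecewise continuous, compactly supported, and not a.e.\ zero. Set $\varphi_n(x):=\varphi(x/n)$ and
\[
S_n(g):=\frac1{v_n}\sum_{x\in\Z^d}\left(g(u^\theta_T(x))-\E[g(u^\theta_T(0))]\right)\varphi_n(x),
\qquad v_n^2:=\frac1{\gamma_T}\int_0^T\|P_r\varphi_n\|_{\ell^2}^2\,\d r.
\]

\begin{theorem}\label{th:CLT}
Suppose that $\beta<1$. Let $T=T_n\to\infty$ at an arbitrary rate if $d\ge3$, and with $T_n=O(n^2)$ if $d=2$. For every $\theta$, the sequence $S_n(\mathrm{id})$ converges in law to $\mathrm N(0,\overline{\sigma^2}(\theta))$.

Moreover, there is a countable set $\mathscr E=\mathscr E(\sigma,L)$, empty when $d=2$, with the following property. If $\sigma(\theta)\ne0$, $\theta\notin\mathscr E$, and $g$ is Lipschitz and $C^1$, then $\bar g'(\theta)$ exists and
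\begin{equation}\label{BG}
\|S_n(g)-\bar g'(\theta)S_n(\mathrm{id})\|_2\to0.
\end{equation}
In particular, $S_n(g)$ converges in law to $\mathrm N(0,\bar g'(\theta)^2\,\overline{\sigma^2}(\theta))$.
\end{theorem}

Note that $v_n^2$ is the variance for additive noise. Hence the limit field is a white noise if $T\ll n^2$, and the Edwards--Wilkinson field if $T\sim tn^2$. It is the Gaussian free field if $T\gg n^2$ and $d\ge3$. The threshold $\beta=1$ cannot be raised, since $\overline{\sigma^2}(\theta)=\beta^2\theta^2/(1-\beta^2)$ in the linear case.

For linear equations and directed polymers, Gaussian fluctuations are known in the whole $L^2$ region \cite{CSZ,CNN,LZ,NN}. For nonlinear $\sigma$ the earlier results concern SPDEs on $\R^d$ and $g=\mathrm{id}$. Gu and Li \cite{GuLi} treated $d\ge3$ with sufficiently weak noise. Tao \cite{Tao} and Dunlap and Graham \cite{DGr2} treated $d=2$ under Lipschitz restrictions of the kind described above. Relation \eqref{BG} is a fixed-time form of the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}, here for a system whose equilibria are not explicit. We do not know whether $\mathscr E$ is empty when $d\ge3$. We treat neither the case $\beta=1$ nor equations on $\R^d$.

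Theorems \ref{th:coupling}, \ref{th:plane}, and \ref{th:CLT} are proved in Sections \ref{S:coupling}, \ref{S:plane}, and \ref{S:CLT}, in that order.

As for notation, $\|\cdot\|_k$ is the norm of $L^k(\Omega)$, $\lip_f$ is the Lipschitz constant of $f$, and $\mathcal W_1$ is the Wasserstein distance of order one. The filtration $\{\mathcal F_t\}$ is generated by the initial data and the noise. Constants $c$ and $C$ may change from line to line.

\section{A coupling theorem}\label{S:coupling}

\subsection{Preliminaries}

The local central limit theorem \cite{Spitzer} holds in the supremum norm, and therefore also in $\ell^1$. It yields
\begin{equation}\label{slow}
\sup_x\p_t(x)\le Ct^{-d/2},\qquad \lim_{t\to\infty}\frac{\G(\delta t)}{\G(t)}=1\quad[\delta>0],\qquad
\lim_{t\to\infty}\|\p_t(\cdot-x)-\p_t\|_{\ell^1}=0.
\end{equation}
Together with Chebyshev's inequality, it also yields
\begin{equation}\label{TV}
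\lim_{\delta\downarrow0}\,\limsup_{t\to\infty}\,\sup_{(1-\delta)t\le r\le t}\ \sum_y\p_{t-r}(y)\,\|\p_r(\cdot-y)-\p_t\|_{\ell^1}=0.
\end{equation}

Suppose that $\sup_x\|u_0(x)\|_k<\infty$ for some $k\ge2$. Then \eqref{SHE} has a unique solution \cite{SS}, its $k$th moments are bounded on bounded time intervals, and
\begin{equation}\label{mild}
P_su_t(x)=P_{s+t}u_0(x)+\int_0^t\sum_y\p_{s+t-r}(y-x)\Phi(u_r(y))\,\d B_r(y)\qquad[s,t\ge0].
\end{equation}

Let $w=u-v$ be the difference of two solutions, and put $D:=\Phi(u)-\Phi(v)$. Since $|D|\le\lip_\Phi|w|$, the local times of $\pm w(z)$ at zero vanish \cite[Lemma IX.3.3]{RY}. Also, $\pm\bm1_{\{\pm w>0\}}Lw\le Lw^\pm$. Therefore Tanaka's formula gives
\begin{equation}\label{Tanaka}
\d w_r^\pm(z)=\left(Lw_r^\pm(z)-\alpha_r^\pm(z)\right)\d r\pm\bm1_{\{\pm w_r(z)>0\}}D_r(z)\,\d B_r(z),
\qquad\text{with }\alpha^\pm\ge0.
\end{equation}
It follows that
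\begin{equation}\label{contr}
\E[w_t^\pm(x)\mid\mathcal F_s]\le P_{t-s}w_s^\pm(x)\qquad[s\le t].
\end{equation}
This contains the comparison principle. Let $\rho:=\int_0^\infty\e^{-t}\p_t\,\d t$, so that $P_t\rho\le\e^t\rho$. By \eqref{contr}, the solution map extends by continuity to initial data in $\ell^1(\rho)$, and defines a Feller process on that space.

Now fix $b\in(0,1)$, $M<\infty$, and $k>2$ with $(k-1)b<1$. We use the following condition on the pair $(\Phi,t)$:
\begin{equation}\label{A}
\text{$\Phi$ is Lipschitz, and }\ \G(t)\Phi(z)^2\le M+bz^2\ \text{ for all }z\in\R.
\end{equation}
If $\beta<1$, then \eqref{scale} satisfies \eqref{A} for all $t\le T$, with $b$ and $M$ independent of $T$.

\begin{lemma}\label{lem:mom}
Assume \eqref{A} and $\sup_x\|u_0(x)\|_k\le m$. There is $C=C(b,M,k)$ such that, whenever $s+r\le t$,
\[
\|u_r(x)\|_k^2+\G(t)\|\Phi(u_r(x))\|_k^2\le C(1+m^2)
\]
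and
\[
\|P_su_r(x)-P_{s+r}u_0(x)\|_k^2\le C(1+m^2)\,\frac{\G(s+r)-\G(s)}{\G(t)}.
\]
\end{lemma}

\begin{proof}
Let $N$ be a continuous martingale with $\d\langle N\rangle_s=a_s\,\d s$. It\^o's formula and H\"older's inequality give
\begin{equation}\label{BDG}
\|N_r\|_k^2\le\|N_0\|_k^2+(k-1)\int_0^r\|a_s\|_{k/2}\,\d s.
\end{equation}
Apply this to \eqref{mild}, and recall that $\|\p_s\|_{\ell^2}^2=\p_{2s}(0)$. The finite number $X:=\sup_{r\le t,\,x}\|u_r(x)\|_k^2$ then satisfies $X\le m^2+(k-1)(M+bX)$. This proves the first bound. The second follows from the first, \eqref{mild}, and \eqref{BDG}.
\end{proof}

\subsection{Proof of Theorem \ref{th:coupling}}

We prove the following uniform statement. Its error term does not depend on $\lip_\Phi$.

\begin{theorem}\label{th:LE}
For every $m<\infty$ there is a function $\epsilon(t)\downarrow0$ as $t\to\infty$, which depends only on $L,b,M,k,m$, with the following property. If \eqref{A} holds and $\|u_0(y)\|_k,\|v_0(y)\|_k\le m$ for all $y$, then
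\[
\E|u_t(x)-v_t(x)|\le\E|P_t(u_0-v_0)(x)|+\epsilon(t)\qquad\text{for all }x\in\Z^d.
\]
\end{theorem}

The key estimate says that if $w^+$ and $w^-$ both have mass within diffusive distance of a point, then some of that mass must cancel.

\begin{proposition}\label{pr:ann}
Under the hypotheses of Theorem \ref{th:LE}, there is $C=C(b,M,k,m)$ such that for all $K>0$, $y\in\Z^d$, and $0\le s_0<s_0+s\le t$,
\[
\E\left[P_sw^+_{s_0}(y)\,P_sw^-_{s_0}(y)\right]\le K\left(\E P_s|w_{s_0}|(y)-\E|w_{s_0+s}(y)|\right)+CK^{2-k}.
\]
\end{proposition}

We derive the two theorems first, and prove the proposition afterward.

\begin{proof}[Proof of Theorem \ref{th:LE}]
Fix $\delta\in(0,1)$, $N\in\N$, and $K>0$. Put $s:=\delta t/N$ and, for $0\le j\le N$,
\[
t_j:=(1-\delta)t+js,\qquad m_j:=\E P_{t-t_j}|w_{t_j}|(x).
\]
By \eqref{contr}, $2m\ge m_0\ge\dots\ge m_N=\E|w_t(x)|$. Choose $j<N$ with $m_j-m_{j+1}\le2m/N$, and write $r:=t_{j+1}$. For every function $f$,
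\[
P_s|f|=|P_sf|+2\min(P_sf^+,P_sf^-)\le|P_sf|+2\sqrt{P_sf^+\,P_sf^-}.
\]
Take $f=w_{t_j}$ and apply $\E P_{t-r}$. Jensen's inequality and Proposition \ref{pr:ann} give
\[
\E|w_t(x)|\le m_j\le\sum_y\p_{t-r}(y-x)\,\E|P_sw_{t_j}(y)|+2\left(\frac{2mK}N+CK^{2-k}\right)^{1/2}.
\]
By Lemma \ref{lem:mom},
\[
\E|P_sw_{t_j}(y)-P_rw_0(y)|\le C\left(1-\G(s)/\G(t)\right)^{1/2},
\]
and this tends to zero as $t\to\infty$ by \eqref{slow}. Furthermore,
\[
\E|P_rw_0(y)-P_tw_0(x)|\le2m\|\p_r(\cdot-y)-\p_t(\cdot-x)\|_{\ell^1}.
\]
The average of the right side over $y$ is controlled by \eqref{TV}. All of these errors are uniform in $\Phi$, $u_0$, $v_0$, and $x$. Let $t\to\infty$, $N\to\infty$, $K\to\infty$, and $\delta\downarrow0$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:coupling}]
The lower bound is Jensen's inequality, because $\E[w_T\mid\mathcal F_0]=P_Tw_0$. For the upper bound, truncate $u_0$ and $v_0$ at $\pm m$ and apply Theorem \ref{th:LE}. By \eqref{contr} and uniform integrability, the truncation error tends to zero as $m\to\infty$, uniformly in $T$ and $x$.
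\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:ann}]
Let $s_1:=s_0+s$, and set $A^\pm_r:=P_{s_1-r}w^\pm_r(y)$ for $r\in[s_0,s_1]$. By \eqref{Tanaka},
\[
A^\pm_r=A^\pm_{s_0}+N^\pm_r-\Lambda^\pm_r,
\]
where $N^\pm$ and $\Lambda^\pm$ are continuous and start from zero, $\Lambda^\pm$ is nondecreasing, and
\[
\d N^\pm_r=\pm\sum_z\p_{s_1-r}(z-y)\bm1_{\{\pm w_r(z)>0\}}D_r(z)\,\d B_r(z).
\]
At each time, $N^+$ and $N^-$ are driven by disjoint sets of Brownian motions. Hence $\langle N^+,N^-\rangle=0$.

Let $A:=A^++A^-$ and $\tau:=\inf\{r\ge s_0:A_r\ge K\}\wedge s_1$. The product rule on $[s_0,\tau]$ gives
\[
\E[A^+_{s_0}A^-_{s_0}]\le\E[A^+_\tau A^-_\tau]+K\,\E[\Lambda^+_{s_1}+\Lambda^-_{s_1}]
=\E[A^+_\tau A^-_\tau]+K\,\E[A_{s_0}-A_{s_1}].
\]
Now $A^+_{s_1}A^-_{s_1}=w^+_{s_1}(y)w^-_{s_1}(y)=0$. So, with $A_*:=\sup_rA_r$,
\[
A^+_\tau A^-_\tau\le A_*^2\bm1_{\{A_*\ge K\}}\le K^{2-k}A_*^k.
\]
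Finally, $A_*\le A_{s_0}+\sup_r|N^+_r+N^-_r|$ and $|D|\le|\Phi(u)|+|\Phi(v)|$. Doob's inequality, \eqref{BDG}, and Lemma \ref{lem:mom} show that $\|A_*\|_k\le C$.
\end{proof}

\subsection{Invariant laws}

The first assertion of the next corollary is known \cite{Shiga}. We include its short proof.

\begin{corollary}\label{cor:inv}
Let $d\ge3$ and $\beta<1$. For every $\theta\in\R$, the law of $u^\theta_t$ converges to a translation-invariant law $\nu_\theta$ that is invariant for \eqref{SHE}. Every invariant law whose coordinates are uniformly integrable is a mixture of the laws $\nu_\theta$.
\end{corollary}

\begin{proof}
Extend $B$ to negative times. Let $U^t$ be the value at time $0$ of the solution started from $\theta$ at time $-t$. By Theorem \ref{th:LE} and Lemma \ref{lem:mom},
\[
\E|U^{t+s}(x)-U^t(x)|\le\E|P_tu^\theta_s(x)-\theta|+\epsilon(t)\le C\left(1-\G(t)/\G(\infty)\right)^{1/2}+\epsilon(t).
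\]
Thus $U^t$ converges in $L^1(\Omega;\ell^1(\rho))$. The limit law $\nu_\theta$ is translation invariant, and it is invariant by the Feller property.

Now let $u_0$ have an invariant law with uniformly integrable coordinates, and put $\theta_t:=P_tu_0(0)$. Truncation, Theorem \ref{th:LE}, and the last part of \eqref{slow} give $\E|u_t(x)-u_t^{\theta_t}(x)|\to0$ for each $x$. Let $\Xi$ be a bounded Lipschitz function of finitely many coordinates. The maps $\theta\mapsto\E\,\Xi(u_t^\theta)$ are uniformly Lipschitz by \eqref{contr}, and $\{\theta_t\}$ is tight. Hence
\[
\E\,\Xi(u_0)=\E\,\Xi(u_t)=\E[\nu_{\theta_t}(\Xi)]+o(1).
\]
Let $t\to\infty$ along a sequence for which $\theta_t$ converges in law.
\end{proof}

\subsection{Convexity}

The next lemma is essentially due to Cox, Fleischmann, and Greven \cite{CFG}. We give the argument in the form that we need.

\begin{lemma}\label{lem:cvx}
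Let $g$ be convex and Lipschitz, and set $\Psi(\xi):=\E[g(u^\xi_t(0))]$. For every bounded $f\ge0$, the map $\eta\mapsto\Psi(\xi+\eta f)$ is convex on $\R$. Also, $\Psi$ does not decrease if $|\Phi|$ is increased pointwise.
\end{lemma}

\begin{proof}
Let $\mathscr K$ be the class of Lipschitz functions $\Xi$ on $\ell^1(\rho)$ such that
\[
\Xi(\xi+f+f')-\Xi(\xi+f)-\Xi(\xi+f')+\Xi(\xi)\ge0\qquad\text{for all bounded }f,f'\ge0.
\]
By telescoping and continuity, it suffices to check this when each of $f$ and $f'$ is supported at one site. So the condition says that $\Xi$ is convex in each coordinate, and that its increments in one coordinate are nondecreasing in every other coordinate. The function $\xi\mapsto g(\xi(0))$ lies in $\mathscr K$, and $\Xi\mapsto\Xi\circ P_h$ preserves $\mathscr K$.

The semigroup of the one-dimensional diffusion $\d z=\Phi(z)\,\d W$ preserves monotonicity, Lipschitz constants, and convexity. On convex functions it is nondecreasing in $|\Phi|$; see \cite{Hajek,Hobson}. We apply it to one coordinate at a time and pass to the limit. This shows that running independent diffusions at all sites preserves $\mathscr K$, and is nondecreasing in $|\Phi|$ on $\mathscr K$.

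Consequently both assertions hold for the process $u^{(h)}$ that runs these diffusions and applies $P_h$ at times $h,2h,\ldots$. With $[s]:=h\lfloor s/h\rfloor$,
\[
u_t^{(h)}(x)=P_{[t]}\xi(x)+\int_0^t\sum_y\p_{[t]-[s]}(y-x)\Phi(u^{(h)}_s(y))\,\d B_s(y).
\]
Since $\|\p_t-\p_s\|_{\ell^1}\le2|t-s|$, Gronwall's lemma gives $u_t^{(h)}(0)\to u_t^\xi(0)$ in $L^2$ as $h\downarrow0$, for bounded $\xi$. The case of general $\xi$ follows from \eqref{contr}.
\end{proof}

\section{The phase transition in the plane}\label{S:plane}

In this section $d=2$, and $t(q)=t_T(q)$ is defined by $\G(t(q))=q\,\G(T)$.

\subsection{The subcritical phase}

We prove more than Theorem \ref{th:plane}(i), by letting the coefficient vary with $T$. Let $I$ be an open interval. Let $\sigma$ be continuous on $\bar I$ and nonzero on $I$. Let $\sigma_T$ be Lipschitz functions that vanish on $\partial I$, converge to $\sigma$ locally uniformly on $\bar I$, and satisfy $\sigma_T(z)^2\le M+bz^2$ for a fixed $b<1$. Take $\Phi=\sigma_T/\sqrt{\G(T)}$, and let $\mu^T_{q,a}$ be the law of $u^a_{t(q)}(0)$.

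\begin{proposition}\label{pr:plane}
Problem \eqref{PDE} has a unique solution $H$. As $T\to\infty$, the laws $\mu^T_{q,a}$ converge in $\mathcal W_1$, locally uniformly on $[0,1]\times\bar I$. The limit $\mu_{q,a}$ is the law of $Y_q$, where
\begin{equation}\label{SDE}
\d Y_r=\sqrt{H(q-r,Y_r)}\,\d W_r,\qquad Y_0=a,\qquad\text{with absorption at }\partial I.
\end{equation}
Moreover,
\begin{equation}\label{second}
H(q,a)=\int\sigma^2\,\d\mu_{q,a}\qquad\text{and}\qquad\int z^2\,\mu_{q,a}(\d z)=a^2+qH(q,a).
\end{equation}
If $g$ is continuous and $O(1+z^2)$, then $F(q,a):=\int g\,\d\mu_{q,a}$ is of class $C^{1,2}$ on $(0,1]\times I$, and
\begin{equation}\label{linPDE}
\partial_qF=\tfrac12H\,\partial_a^2F.
\end{equation}
\end{proposition}

\begin{proof}
Fix $Q>1$ and $k>2$ with $(k-1)bQ<1$. Then \eqref{A} holds for all $t\le t(Q)$, with $(bQ,MQ)$ in place of $(b,M)$. We work on $[0,Q]\times\bar I$ and proceed in four steps.

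\medskip\noindent\textbf{Step 1.} \emph{Along a subsequence of any sequence $T\to\infty$, the laws $\mu^T_{q,a}$ converge locally uniformly to a continuous family $\mu_{q,a}$.}

By \eqref{contr} and Lemma \ref{lem:mom}, $\mu^T_{q,a}$ is supported in $\bar I$, its $k$th moment is $O(1+|a|^k)$, and
\[
\mathcal W_1(\mu^T_{q,a},\mu^T_{q,a'})\le|a-a'|,\qquad\mathcal W_1(\mu^T_{q,a},\delta_a)\le C(1+|a|)\sqrt q.
\]
For $0\le q<q'\le Q$, put $\xi:=u^a_{t(q')-t(q)}$ and $\Delta_T:=P_{t(q)}\xi(0)-a$. By \eqref{mild}, Lemma \ref{lem:mom}, and a change of variables in the It\^o isometry,
\begin{equation}\label{DeltaT}
\E\Delta_T=0,\qquad\|\Delta_T\|_k^2\le C(1+a^2)(q'-q),\qquad
\E\Delta_T^2=\int_q^{q'}\E\left[\sigma_T^2\big(u^a_{t(q')-t(r)}(0)\big)\right]\d r.
\end{equation}
Apply Theorem \ref{th:LE} over a time interval of length $t(q)$, with initial data $\xi$ and the constant $a+\Delta_T$. The first term in that theorem vanishes at $x=0$. So, for $a$ in a bounded set,
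\begin{equation}\label{Markov}
\mathcal W_1\left(\mu^T_{q',a},\ \E\mu^T_{q,a+\Delta_T}\right)\le\epsilon(t(q)).
\end{equation}
In particular, $\mathcal W_1(\mu^T_{q',a},\mu^T_{q,a})\le C\sqrt{q'-q}+\epsilon(t(q))$. Since $t(q)\to\infty$ for each $q>0$, the family is asymptotically equicontinuous. The Arzel\`a--Ascoli argument completes Step 1.

Fix such a limit. Define $F:=\int g\,\d\mu_{q,a}$ and $H:=\int\sigma^2\,\d\mu_{q,a}$. Because $k>2$, these functions are continuous and $O(1+a^2)$, and $\int\sigma_T^2\,\d\mu^T_{q,a}\to H(q,a)$ locally uniformly. Also, $\mu_{q,a}=\delta_a$ if $q=0$ or $a\in\partial I$.

\medskip\noindent\textbf{Step 2.} \emph{For all $q<q'$ and $a$ there is a random variable $\Delta$ such that}
\begin{equation}\label{MV}
\begin{gathered}
F(q',a)=\E F(q,a+\Delta),\qquad\E\Delta=0,\\
\E\Delta^2=(q'-q)H(q',a),\qquad\|\Delta\|_k^2\le C(1+a^2)(q'-q).
\end{gathered}
\end{equation}

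If $r<q'$, then $t(r)/t(q')\to0$ by \eqref{slow}. Hence $t(q')-t(r)=t(q'-o(1))$, again by \eqref{slow}. It follows from \eqref{DeltaT} that $\E\Delta_T^2\to(q'-q)H(q',a)$. Let $\Delta$ be a weak limit point of $\Delta_T$. Then \eqref{MV} follows from \eqref{Markov}, whose left side is zero when $q=0$.

The case $q=0$ gives \eqref{second}. If $H(q,a)=0$, then $\mu_{q,a}=\delta_a$ by \eqref{second}, and so $\sigma(a)=0$. Therefore $H>0$ on $[0,Q]\times I$.

\medskip\noindent\textbf{Step 3.} \emph{$F$ is a classical solution of \eqref{linPDE} on $(0,Q)\times I$. In particular, $H$ solves \eqref{PDE}.}

Suppose that a smooth function $\psi$ touches $F$ from above near a point $(q,a)\in(0,Q)\times I$. Apply \eqref{MV} to the pair $q-h<q$. For fixed $\eta>0$, the event $\{|\Delta|>\eta\}$ contributes $O(h^{k/2})=o(h)$. Taylor's formula then gives
\[
0=\E F(q-h,a+\Delta)-F(q,a)\le h\left(-\partial_q\psi+\tfrac12H\,\partial_a^2\psi\right)(q,a)+o(h).
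\]
The same argument applies from below. So $F$ is a viscosity solution of the linear equation \eqref{linPDE}, which is locally uniformly parabolic.

Continuous viscosity solutions of such equations are locally H\"older continuous. This is the Krylov--Safonov estimate; see \cite{Wang,IS}. The choice $g=\sigma^2$ shows that the coefficient $H$ is itself locally H\"older. On a compact rectangle in $(0,Q)\times I$, equation \eqref{linPDE} therefore has a classical solution with the same parabolic boundary values as $F$ \cite[Chapter 3]{Friedman}. A classical solution can serve as a test function, so it coincides with $F$ by the maximum principle.

\medskip\noindent\textbf{Step 4.} \emph{The solution of \eqref{PDE} is unique, and it determines $\mu_{q,a}$.}

We integrate in time, as is customary for filtration equations. Any solution satisfies $\partial_q\log H=\frac12\partial_a^2H$. Integrate this over $[\eta,q]$ and let $\eta\downarrow0$. We find that
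\begin{equation}\label{U}
U(q,a):=\int_0^qH(r,a)\,\d r\qquad\text{satisfies}\qquad\partial_a^2U=2\log(H/\sigma^2)\quad\text{on }[0,1]\times I.
\end{equation}
Given two solutions $H_1$ and $H_2$, let $X:=U_1-U_2$. Then $\partial_qX=H_1-H_2$ and $\partial_a^2X=2\log(H_1/H_2)$. Hence $\partial_qX=\frac12\ell\,\partial_a^2X$, where $\ell$ is the logarithmic mean of $H_1$ and $H_2$. In particular, $0<\ell\le C(1+a^2)$.

The function $X$ is $O(1+a^2)$ and vanishes on the parabolic boundary. For large $K$, the function $\psi:=\e^{Kq}(1+a^2)^2$ satisfies $\partial_q\psi>\frac12\ell\,\partial_a^2\psi$. So $\pm X-\eta\psi$ cannot have a positive maximum, for any $\eta>0$. Thus $X=0$ and $H_1=H_2$.

The coefficient in \eqref{SDE} has linear growth, and is locally Lipschitz in $I$ for $r<q$. So $Y$ is well defined, and it is an $L^2$-bounded martingale on $[0,q]$. For bounded $g$, It\^o's formula shows that $F(q-r,Y_r)$ is a martingale. Hence $\mu_{q,a}$ is the law of $Y_q$. All subsequential limits in Step 1 therefore agree.
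\end{proof}

Theorem \ref{th:plane}(i) is the case $\sigma_T=\sigma$ and $q=1$.

\begin{remark}
Proposition \ref{pr:plane} also applies without attenuation. Let $\Phi$ be a fixed Lipschitz function with $\Phi(0)=0$ and $\Phi(z)\sim z^\alpha$ as $z\to\infty$, where $0<\alpha<1$. Put $A_T:=\G(T)^{1/(2-2\alpha)}$, and start \eqref{SHE} from $aA_T$ with $a>0$. Then $u/A_T$ corresponds to $\sigma_T(z)=\Phi(A_Tz^+)/A_T^\alpha$. Hence $u_T(0)/A_T$ converges in law to $\mu_{1,a}$ for $\sigma(z)=z^\alpha$. Universality of this type was studied for hierarchical mean-field systems in \cite{BCGH}.
\end{remark}

\subsection{Proof of Theorem \ref{th:plane}(ii)}

We may assume that $\sigma>0$ on $(0,\infty)$ and $\sigma=0$ elsewhere. Choose $\kappa>1$ and $C_0$ such that $\sigma(z)^2\ge\kappa z^2-C_0$ for all $z\ge0$. For $A\ge1$, Proposition \ref{pr:plane} applies to the bounded coefficient $\sigma\wedge A$. Denote the resulting objects by $H_A$ and $\mu^A_{q,a}$.

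By Lemma \ref{lem:cvx}, the integral of a convex Lipschitz function against $\mu^A_{q,a}$ is convex in $a$ and nondecreasing in $A$. By \eqref{linPDE}, it is then nondecreasing in $q$. These facts extend to the function $z^2$ by monotone approximation. Together with \eqref{second} and the comparison principle, they show that
\begin{equation}\label{mono}
a^2+qH_A(q,a)\quad\text{is nondecreasing in each of $A$, $q$, and $a\ge0$.}
\end{equation}
Also, \eqref{second} gives $H_A\le\lip_\sigma^2(a^2+qH_A)$. Hence
\begin{equation}\label{small}
H_A(q,a)\le2\lip_\sigma^2a^2\qquad\text{for }q\le q_0:=(2\lip_\sigma^2)^{-1}.
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{Suppose that $\sup_AH_A(Q,a_0)<\infty$ for some $Q\in(1/\kappa,1)$ and $a_0>0$. Then for every $Q'<Q$ we have $H_A\le C(1+a^2)$ on $[0,Q']\times[0,\infty)$, uniformly in $A$.}

By \eqref{mono} and \eqref{small}, $H_A$ is bounded on $[0,Q]\times[0,a_0]$, uniformly in $A$. Define
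\[
y_A(a):=\int_0^Q(Q-q)H_A(q,a)\,\d q=\int_0^QU_A(q,a)\,\d q,
\]
with $U_A$ as in \eqref{U}. Take $A>a_0\lip_\sigma$. On $[a_0/2,A/\lip_\sigma]$ we have $\sigma(a)\wedge A=\sigma(a)\ge ca$. On that interval, \eqref{U} and Jensen's inequality for $\log[(Q-q)H_A]$ give
\[
y_A''(a)=2\int_0^Q\log\frac{H_A(q,a)}{\sigma(a)^2}\,\d q
\le2Q\log\frac{\e\,y_A(a)}{Q^2\sigma(a)^2}\le2Q\log\frac{C_1y_A(a)}{a^2},
\]
where $C_1$ does not depend on $A$.

The mean value theorem provides $a_1\in[a_0/2,a_0]$ at which $y_A$ and $y_A'$ are bounded uniformly in $A$. So we can choose $K$, independently of $A$, such that
\[
y_A(a_1)<Ka_1^2,\qquad y_A'(a_1)<2Ka_1,\qquad Q\log(C_1K)<K.
\]
The function $y_A(a)-Ka^2$ has negative value and slope at $a_1$, and it is concave for as long as it is negative. Therefore it stays negative on $[a_1,A/\lip_\sigma]$. Since $y_A$ is nondecreasing in $A$, we obtain $y_A(a)\le Ka^2$ for all $a\ge a_0$ and all $A$. Finally, $qH_A$ is nondecreasing in $q$, so $H_A(q,a)\le Cy_A(a)$ for $q_0\le q\le Q'$. This and \eqref{small} complete Step 1.

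\medskip\noindent\textbf{Step 2.} \emph{$H_A(Q,a_0)\to\infty$ as $A\to\infty$, for all $Q\in(1/\kappa,1)$ and $a_0>0$.}

Otherwise Step 1 applies. Choose $Q'\in(1/\kappa,Q)$ and fix $a>0$. By Step 1 and \eqref{SDE}, the fourth moment of $\mu^A_{Q',a}$ is bounded in $A$. Hence $\int[\sigma^2-(\sigma\wedge A)^2]\,\d\mu^A_{Q',a}\to0$, and \eqref{second} yields
\[
H_A(Q',a)\ge\kappa\left(a^2+Q'H_A(Q',a)\right)-C_0-o(1).
\]
Since $\kappa Q'>1$, this forces $\kappa a^2\le C_0$. That is false for large $a$.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.}

Let $g(z):=z\wedge1$ and $F_A:=\int g\,\d\mu^A_{q,a}$. Then $F_A$ is concave in $a$ and nonincreasing in $q$ and $A$, and $0\le F_A\le g$. Fix $Q\in(1/\kappa,1)$ and set $f_A(a):=\int_Q^1F_A(q,a)\,\d q$. By \eqref{linPDE},
\[
0\le-f_A''(a)=2\int_Q^1\frac{-\partial_qF_A(q,a)}{H_A(q,a)}\,\d q\le\frac2{\min_{Q\le q\le1}H_A(q,a)}.
\]
By Step 2 and \eqref{mono}, the right side tends to zero locally uniformly in $a>0$. So the decreasing limit of $f_A$ is affine on $(0,\infty)$. It lies between $0$ and $a\wedge1$, and hence it is zero. Lemma \ref{lem:cvx} now gives
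\[
\limsup_{T\to\infty}\E[u_T^\theta(0)\wedge1]\le F_A(1,\theta)\le\frac{f_A(\theta)}{1-Q},
\]
and the right side tends to zero as $A\to\infty$.\qed

\section{The central limit theorem}\label{S:CLT}

Throughout this section $\beta<1$, and $T=T_n$ is as in Theorem \ref{th:CLT}. Put $\tau:=T\wedge n^2$. Call a sequence $r=r_n\le T$ \emph{long} if $\G(r)/\gamma_T\to1$. For fixed $\delta>0$, every sequence in $[\delta\tau,T]$ is long. Corollary \ref{cor:inv}, Proposition \ref{pr:plane}, and Lemma \ref{lem:mom} show that
\begin{equation}\label{long}
\E[g(u^a_r(0))]\to\bar g(a)\qquad\text{if $r$ is long, $a\in\R$, and $g$ is continuous and $O(1+z^2)$}.
\end{equation}
For Lipschitz $g$ the convergence is locally uniform in $a$, by \eqref{contr}.

\subsection{The response to a change in the initial data}

For each $n$, replace $\sigma$ by a mollification $\sigma_n$, with $\|\sigma_n-\sigma\|_\infty\to0$. By Gronwall's lemma, we can take $\sigma_n$ so close to $\sigma$ that every solution changes by at most $n^{-2d}$ in $L^2$, at all sites and all times up to $T$. This affects neither \eqref{long} nor the conclusions of Theorem \ref{th:CLT}; note that $v_n\to\infty$ by \eqref{vn} below. The estimates of Section \ref{S:coupling} are uniform in the coefficient. So we may assume that $\Phi$ is smooth with bounded derivatives. The notation $\bar g$ still refers to $\sigma$.

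The derivative $Z^\xi_r(x,y):=\partial u_r^\xi(x)/\partial\xi(y)$ solves the linearization of \eqref{SHE}. It is nonnegative and has mean $\p_r(y-x)$. For bounded continuous $h$, define
\[
J_r^h(\xi;x,y):=\E\left[h(u_r^\xi(x))Z_r^\xi(x,y)\right].
\]
This is linear and nondecreasing in $h$, and $J^1_r=\p_r(y-x)$. In particular, $|J^h_r|\le\|h\|_\infty\p_r(y-x)$.

The Malliavin derivative $D_{s,y}u_t(x)$ solves the same linear equation from time $s$, with initial value $\Phi(u_s(y))\bm1_{\{x=y\}}$. So for Lipschitz $g\in C^1$, the Clark--Ocone formula reads
\begin{equation}\label{CO}
g(u^\theta_t(x))-\E[g(u^\theta_t(x))]=\int_0^t\sum_yJ^{g'}_{t-s}(u^\theta_s;x,y)\,\Phi(u^\theta_s(y))\,\d B_s(y).
\end{equation}
Representations of this kind are used in \cite{CKNP,Deuschel94}. We have no uniform bound on the second moments of $Z$. The next result takes the place of such a bound.

For rational $a<a'$, let $h_{a,a'}$ equal $0$ on $(-\infty,a]$, equal $1$ on $[a',\infty)$, and be affine in between. If $g'=h_{a,a'}$, then $\bar g$ is convex by Lemma \ref{lem:cvx}. Let $\mathscr E$ be the set of $\theta\in\{\sigma\ne0\}$ at which one of these countably many convex functions is not differentiable. This set is countable. It is empty when $d=2$, by Proposition \ref{pr:plane}.

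\begin{proposition}\label{pr:resp}
Suppose that $\sigma(\theta)\ne0$ and $\theta\notin\mathscr E$. Let $g$ be Lipschitz and $C^1$. Then $\bar g'(\theta)$ exists, and for every long sequence $r$,
\begin{equation}\label{resp}
\mathcal D_n(r):=\sum_y\E\left|J^{g'}_r(u^\theta_{T-r};0,y)-\bar g'(\theta)\p_r(y)\right|\to0.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{\eqref{resp} holds if $g$ is also convex and $\bar g'(\theta)$ exists.}

Let $\xi:=u^\theta_{T-r}$, and let $\Psi$ be as in Lemma \ref{lem:cvx} with $t=r$. Let $f=f_n:\Z^d\to[0,1]$ be any random function that is measurable with respect to $\xi$. By Lemma \ref{lem:mom}, $P_r\xi(0)\to\theta$ in $L^2$.

Fix $\eta\in[-1,1]$. Apply Theorem \ref{th:LE} to the initial data $\xi+\eta f$ and the constant $\theta+\eta P_rf(0)$. Together with \eqref{long}, this gives
\begin{equation}\label{finite}
\E\Psi(\xi+\eta f)=\E\,\bar g\big(\theta+\eta P_rf(0)\big)+o(1).
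\end{equation}
For $\eta>0$, Lemma \ref{lem:cvx} yields
\[
\frac{\Psi(\xi)-\Psi(\xi-\eta f)}\eta\le\sum_yf(y)J^{g'}_r(\xi;0,y)\le\frac{\Psi(\xi+\eta f)-\Psi(\xi)}\eta.
\]
Take expectations and use \eqref{finite}. Letting $n\to\infty$ and then $\eta\downarrow0$, we obtain
\[
\E\sum_yf(y)\left(J^{g'}_r(\xi;0,y)-\bar g'(\theta)\p_r(y)\right)\to0.
\]
Take $f$ to be the indicator of the set on which the bracket is positive, and then of its complement. This proves \eqref{resp}.

\medskip\noindent\textbf{Step 2.} \emph{The general case.}

Let $\mathscr L$ be the linear span of the constants and the functions $h_{a,a'}$. By Step 1 and linearity, the proposition holds when $g'\in\mathscr L$. For such $g$, write $\lambda(g'):=\bar g'(\theta)$. Then $\lambda$ is linear and $\lambda(1)=1$.

For $m\in\N$, put $\chi_m:=h_{m,m+1}+1-h_{-m-1,-m}$. This function is nonnegative and equals $1$ for $|z|\ge m+1$. The two functions
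\[
\int_{-\infty}^zh_{m,m+1}\qquad\text{and}\qquad\int_z^\infty(1-h_{-m-1,-m})
\]
are convex and lie between $0$ and $(|z|-m)^+$. Their integrals against $\mu_a$ are thus convex in $a$ and tend to zero pointwise as $m\to\infty$. So the derivatives at $\theta$ tend to zero, and $\lambda(\chi_m)\to0$.

Given $g$ and $\eta>0$, choose $h\in\mathscr L$ with $\|h\|_\infty\le\lip_g$ and $|g'-h|\le\eta$ on $[-m-1,m+1]$. Put $h_\pm:=h\pm(\eta+2\lip_g\chi_m)$. Then $h_-\le g'\le h_+$, and $\lambda(h_+)-\lambda(h_-)\le3\eta$ for large $m$.

The map $g\mapsto\bar g$ preserves monotonicity. Hence all limit points of the difference quotients of $\bar g$ at $\theta$ lie in $[\lambda(h_-),\lambda(h_+)]$. Also, $J^{h_-}\le J^{g'}\le J^{h_+}$. Both assertions follow on letting $\eta\downarrow0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:CLT}}

We write $u=u^\theta$ and $e(r):=1\wedge(n^2/r)^{d/2}$. The assumption on $T$ ensures that $\int_0^Te(r)\,\d r\le C\tau$.

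\medskip\noindent\textbf{Step 1.} \emph{The size of $v_n$.}

If $\|f\|_{\ell^\infty}\le1$ and $\|f\|_{\ell^1}\le n^d$, then \eqref{slow} gives
\begin{equation}\label{heat}
\|P_rf\|_{\ell^\infty}\le Ce(r)\qquad\text{and}\qquad\|P_rf\|_{\ell^2}^2\le Cn^de(r).
\end{equation}
On the other hand, $\|P_r\varphi_n\|_{\ell^2}$ is nonincreasing in $r$. By the local central limit theorem, $n^{-d}\|P_{n^2}\varphi_n\|^2_{\ell^2}$ tends to the squared $L^2$ norm of the convolution of $\varphi$ with a Gaussian density, which is positive. Therefore
\begin{equation}\label{vn}
cn^d\tau\le\gamma_Tv_n^2\le Cn^d\tau\qquad\text{for large }n.
\end{equation}

\medskip\noindent\textbf{Step 2.} \emph{$S_n(\mathrm{id})$ is asymptotically normal.}

By \eqref{mild}, $S_n(\mathrm{id})$ is the terminal value of a continuous martingale with total quadratic variation $\mathcal Q_n(\sigma_n^2)$, where
\[
\mathcal Q_n(\psi):=\frac1{\gamma_Tv_n^2}\int_0^T\sum_yf_r(y)\,\psi(u_{T-r}(y))\,\d r,\qquad f_r:=(P_r\varphi_n)^2.
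\]
By the martingale central limit theorem, it suffices to prove that $\mathcal Q_n(\sigma_n^2)\to\overline{\sigma^2}(\theta)$ in $L^1$. The weights in $\mathcal Q_n$ have total mass one, and $u$ is bounded in $L^k$ for some $k>2$. By approximation, it is therefore enough to prove that $\mathcal Q_n(\psi)\to\bar\psi(\theta)$ in $L^1$ for every compactly supported $\psi\in C^1$.

The times with $T-r\le\delta\tau$ carry weight $O(\delta)$. So \eqref{long} gives $\E\mathcal Q_n(\psi)\to\bar\psi(\theta)$. Next, $\|f_r\|_{\ell^\infty}\le Ce(r)$ and $\|f_r\|_{\ell^1}\le Cn^de(r)$. By \eqref{CO}, Lemma \ref{lem:mom}, and \eqref{heat},
\[
\Var\Big(\sum_yf_r(y)\psi(u_{T-r}(y))\Big)\le\frac C{\gamma_T}\int_0^T\|P_sf_r\|_{\ell^2}^2\,\d s\le\frac{Ce(r)^2n^d\tau}{\gamma_T}.
\]
Minkowski's inequality and \eqref{vn} now yield $\Var\,\mathcal Q_n(\psi)\le C\tau/(n^d\gamma_T)$. This tends to zero, since $\tau\le n^2$, and since $\gamma_T\to\infty$ when $d=2$.

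\medskip\noindent\textbf{Step 3.} \emph{Proof of \eqref{BG}.}

Define
\[
R_r(y):=\sum_x\varphi_n(x)\left(J_r^{g'}(u_{T-r};x,y)-\bar g'(\theta)\p_r(y-x)\right).
\]
By \eqref{CO} and the It\^o isometry,
\[
\|S_n(g)-\bar g'(\theta)S_n(\mathrm{id})\|_2^2=\frac1{\gamma_Tv_n^2}\int_0^T\sum_y\E\left[\sigma_n^2(u_{T-r}(y))R_r(y)^2\right]\d r.
\]
We have the deterministic bound $|R_r(y)|\le CP_r|\varphi_n|(y)\le Ce(r)$. The field $u_{T-r}$ is stationary, so $\sum_y\E|R_r(y)|\le Cn^d\mathcal D_n(r)$. Split the expectation according to whether $\sigma_n^2(u_{T-r}(y))$ exceeds a level $K$. Lemma \ref{lem:mom} and \eqref{vn} then give
\[
\|S_n(g)-\bar g'(\theta)S_n(\mathrm{id})\|_2^2\le\frac C\tau\int_0^Te(r)\left(K\mathcal D_n(r)+K^{1-k/2}\right)\d r.
\]
The function $\mathcal D_n$ is bounded by $2\lip_g$. By Proposition \ref{pr:resp}, it tends to zero uniformly on $[\delta\tau,T]$ for each $\delta>0$. So the upper limit of the right side is at most $C(K\delta+K^{1-k/2})$. Let $\delta\downarrow0$ and then $K\to\infty$. This proves \eqref{BG}, and with Step 2 it completes the proof.\qed

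\end{document}
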